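\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=27mm]{geometry}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{Conj}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{On the order of vanishing of Erd\H{o}s series at $s=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M41, 11J86, 11N35}

\begin{abstract}
Erd\H{o}s conjectured that $L(s,f)=\sum f(n)n^{-s}$ has no zero at $s=1$ if $f$ has period $N$, vanishes on the multiples of $N$ and equals $\pm1$ elsewhere. We prove that such a series can have a zero of arbitrarily large order there. With a period at most $X$, the order can be as large as $(1/\log 2-o(1))\log\log\log X$. Assuming the algebraic independence of logarithms, for which a proof has recently been announced, we show that the order is at most $(2+o(1))\log\log\log X$. Under the same assumption, a zero of order $r$ forces $N$ to be a $q$-th power, where $q$ is the least power of $2$ exceeding $r$, and $q$ cannot be replaced by $2q$. These bounds come from an extension of Okada's criterion to zeros of every order.
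\end{abstract}
\maketitle

\section{Introduction}

An \emph{Erd\H{o}s function} of period $N>1$ is an $N$-periodic function which is $0$ on the multiples of $N$ and $\pm1$ on all other integers. For periodic $f$, let $L(s,f)$ be the meromorphic continuation of $\sum_{n\ge1}f(n)n^{-s}$. Livingston \cite{Liv} recorded the following conjecture in 1965.

\begin{Conj}[Erd\H{o}s]\label{C:E}
If $f$ is an Erd\H{o}s function, then $L(s,f)$ does not vanish at $s=1$.
\end{Conj}

For prime $N$ this follows from the solution of Chowla's problem by Baker, Birch and Wirsing \cite{BBW}. Okada \cite{Ok} turned the equation $L(1,f)=0$ into a linear system and settled the case $2\varphi(N)+1>N$. Murty and Saradha \cite{MS} treated $N\equiv3\bmod4$, and Chatterjee and Murty \cite{CM} treated $82\%$ of the $N\equiv1\bmod 4$. Pathak \cite{Pa} proved the conjecture for almost all functions, and Bharadwaj \cite{Bh} obtained further periods from a criterion based on primitive characters.

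One can ask the same question for \emph{sign functions}, the periodic functions with all values $\pm1$. Here Tengely found a counterexample of period $36$. Bharadwaj \cite[Section 5.1]{Bh} explained it through factors $1-p^{1-s}$ in certain Dirichlet polynomials. He also observed that zeros of higher order lead to non-linear expressions in logarithms of primes.

These higher order zeros are our subject. For periodic $f\neq0$ put
\[
\nu(f)=\ord_{s=1}L(s,f)\ge-1 .
\]
Conjecture \ref{C:E} says that $\nu(f)\le0$ for Erd\H{o}s functions. Our first theorem shows that $\nu(f)$ is not even bounded.

\begin{Th}\label{T:exist}
Let $r\ge1$, and let $q$ be the least power of $2$ exceeding $r$. There is an Erd\H{o}s function $f$ with $\nu(f)\ge r$ whose period $N$ satisfies
\[
\log\log N\ll r^9\,2^r .
\]
One can take $N=m^e$, where $m$ is odd and squarefree and $e$ is an odd multiple of $q$.
\end{Th}

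Theorem \ref{T:exist} is unconditional. The periods are very large and of a special shape, and we show that both features are necessary. For this we use the following standard statement (see \cite{Wa}).

\begin{Conj}[Algebraic independence of logarithms]\label{C:log}
Logarithms of algebraic numbers which are linearly independent over $\Q$ are algebraically independent.
\end{Conj}

This is a special case of Grothendieck's period conjecture for mixed Tate motives over number fields, a proof of which has been announced by Goel \cite{Go}. We have not checked that proof, and we state Conjecture \ref{C:log} as a hypothesis wherever it is used.

Let $\M(N)$ be the set of positive integers all of whose prime factors divide $N$, and put $\lambda(N)=\log(N/\varphi(N))$.

\begin{Th}\label{T:upper}
Assume Conjecture \ref{C:log}. Let $f\ne0$ be a rational valued function of period $N>1$ such that $\max|f|$ is attained at an integer coprime to $N$. If $k\ge0$ is an integer with
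\begin{equation}\label{E:half}
\sum_{\substack{d\in\M(N)\\ \Omega(d)\le k}}\frac1d>\frac{N}{2\varphi(N)},
\end{equation}
then $\nu(f)\le2k$. In particular, $\nu(f)\le2\lambda(N)+O\big(1+\sqrt{\lambda(N)}\big)$.
\end{Th}

For $k=0$, the hypothesis \eqref{E:half} is the inequality $2\varphi(N)>N$ familiar from Okada's work. Since $\lambda(N)\le\log\log\log N+O(1)$ for large $N$, the two theorems give the order of magnitude of the largest possible multiplicity.

\begin{Cor}\label{Cor:growth}
Let $\nu^*(X)$ be the maximum of $\nu(f)$ over the Erd\H{o}s functions of period at most $X$. Then
\[
\Big(\frac1{\log2}-o(1)\Big)\log\log\log X\le\nu^*(X)\le(2+o(1))\log\log\log X .
\]
The lower bound is unconditional, and the upper bound assumes Conjecture \ref{C:log}.
\end{Cor}

The next theorem accounts for the shape of the period. By Theorem \ref{T:exist}, the exponent $q$ in its first part cannot be replaced by $2q$ for any $r$.

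\begin{Th}\label{T:power}
Assume Conjecture \ref{C:log}. Let $f$ have period $N$, let $\nu(f)\ge r\ge1$, and let $q$ be the least power of $2$ exceeding $r$.
\begin{enumerate}
\item If $f$ is an Erd\H{o}s function of period $N$, then $N$ is the $q$-th power of an odd integer.
\item If $f$ is a sign function, then $2^{r+1}\mid N$.
\end{enumerate}
\end{Th}

The case $r=1$ of the second part is due to Murty and Pathak (see \cite[Section 5]{Bh}). We also prove, unconditionally, that the constant $2$ in Theorem \ref{T:upper} is best possible.

\begin{Th}\label{T:sharp}
Let $m$ be squarefree, and let $r$ be an integer with $0\le r<2\lambda(m)-4\sqrt{\lambda(m)}$. There is a rational valued function $f$, with period a power of $m$, such that $f(1)=\max|f|=1$ and $\nu(f)\ge r$.
\end{Th}

\subsection{A vanishing condition of arbitrary order}
Theorems \ref{T:upper} and \ref{T:power} are deduced from the following criterion. For $t\in\M(N)$ we write $v(t)=(v_p(t))_{p\mid N}$.

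\begin{Th}\label{T:crit}
Let $f\neq0$ be a rational valued function of period $N>1$, and let $r\ge1$. Consider the following statements.
\begin{enumerate}
\item $\nu(f)\ge r$.
\item For polynomials $Q$ in variables indexed by the primes dividing $N$,
\begin{align}
\sum_{t\in\M(N)}\frac{f(at)}{t}\,Q(v(t))&=0 &&\text{if }(a,N)=1\text{ and }\deg Q<r, \tag{$A_r$}\\
\sum_{a\in(\Z/N\Z)^*}\ \sum_{t\in\M(N)}\frac{f(at)}{t}\,Q(v(t))&=0 &&\text{if }\deg Q\le r. \tag{$B_r$}
\end{align}
\item $L(s,f)$ is a finite sum of terms $(1-p_1^{1-s})\cdots(1-p_r^{1-s})L(s,g)$, where the $p_i$ are primes dividing $N$, not necessarily distinct, and $g$ is a rational valued periodic function of mean zero.
\end{enumerate}
Then $(2)\Rightarrow(3)\Rightarrow(1)$. Under Conjecture \ref{C:log}, the three statements are equivalent.
\end{Th}

For $r=1$ Baker's theorem can replace Conjecture \ref{C:log}, and (2) is a form of Okada's criterion.

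\subsection{New ingredients and comparison with earlier methods}
\begin{enumerate}
\item \textbf{Subset sums in a ring of jets.} Following a suggestion in the last section of \cite{Bh}, we take $f(n)$ to depend only on $(n,N)$. Then $L(s,f)/\zeta(s)$ is a polynomial in the quantities $p^{-s}$. We make it vanish to high order in all these variables at once. This is an exact subset sum problem in a ring of large rank.
\item \textbf{Absorbing the error.} We first solve that problem approximately, then correct it modulo a suitable integer, and finally remove the remaining error with a reserve of disjoint sets having equal sums. The pigeonhole principle supplies the reserve, as in Birch's work \cite{Bi} on sums of the numbers $p^aq^b$. Taking products over many pairs of primes keeps the period within the required bound.
\item \textbf{A sieve weight.} The earlier size arguments apply the triangle inequality directly to Okada's equations. Condition $(A_r)$ lets us insert a polynomial weight first. We choose a square, as in Selberg's sieve \cite{Se}.
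\end{enumerate}

\subsection{Organisation of the paper}
Section \ref{S:pre} collects the facts needed for Theorem \ref{T:crit}, which is proved in Section \ref{S:crit}. Section \ref{S:exist} contains the proof of Theorem \ref{T:exist} and can be read independently. Theorems \ref{T:upper} and \ref{T:sharp} are proved in Section \ref{S:sieve}, and Theorem \ref{T:power} in Section \ref{S:parity}. Section \ref{S:end} lists what remains open.

\subsection{Notations}
The letters $p$ and $\ell$ denote primes, and $\Omega(d)$ counts the prime factors of $d$ with multiplicity. We write $\rho(f)$ for the mean of a periodic function $f$, which is also the residue of $L(s,f)$ at $s=1$. The constant function $1$ is denoted by $\one$. We use the usual multi-index notation, and inequalities between multi-indices are coordinatewise.

\section{Basic definitions and preliminary results}\label{S:pre}

\subsection{Functions of Dirichlet type}
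A function of period $N$ is of \emph{Dirichlet type} if it is supported on the integers coprime to $N$.

\begin{Lemma}\label{L:BBW}
Let $g$ be a rational valued function of Dirichlet type with $\rho(g)=0$.
\begin{enumerate}
\item If $L(1,g)=0$, then $g=0$.
\item $L(1,g)$ is a linear combination, with algebraic coefficients, of logarithms of algebraic units.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first part is contained in \cite[Theorem 1]{BBW}. The second is \cite[Proposition 1]{Bh}, and we recall the reason. The function $g$ is a combination of non-principal characters with algebraic coefficients, and Euler factors at $s=1$ are algebraic. For a primitive character $\chi$ modulo $d>1$ and $\xi=\exp(2\pi i/d)$, the value $L(1,\chi)$ is an algebraic multiple of
\[
\sum_{(a,d)=1}\overline\chi(a)\big(\log(1-\xi^a)-\log(1-\xi)\big),
\]
and each $(1-\xi^a)/(1-\xi)$ is a unit.
\end{proof}

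\subsection{An integral basis}
Put $V_tf(n)=f(n/t)$ if $t\mid n$, and $V_tf(n)=0$ otherwise. Then $V_{tt'}=V_tV_{t'}$ and $L(s,V_tf)=t^{-s}L(s,f)$.

For each prime power $p^c>1$, fix a set $T(p^c)$ of units modulo $p^c$ which maps bijectively onto the units modulo $p^{c-1}$. Let $\mathcal B_d$ consist of the indicator functions of the unit classes $a\bmod d$ such that $a\notin T(p^c)$ whenever $p^c\,\|\,d$. Thus $\mathcal B_1=\{\one\}$. The following lemma is a version of Kubert's argument for the universal distribution \cite{Ku}.

\begin{Lemma}\label{L:basis}
The functions $V_tb$, with $b\in\mathcal B_d$ and $dt\mid N$, form a $\Z$-basis of the integer valued functions of period $N$. Moreover, $\sum_{d\mid N}|\mathcal B_d|=\varphi(N)$.
\end{Lemma}

\begin{proof}
We have $|\mathcal B_d|=\prod_{p^c\|d}(\varphi(p^c)-\varphi(p^{c-1}))$, which gives the last assertion. The proposed basis therefore has $\sum_{t\mid N}\varphi(N/t)=N$ members, and it suffices to show that they span.

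By induction on $N$, their span contains $g$ and $V_pg$ for every integer valued $g$ of period $N/p$. In particular, it contains the indicator of each non-unit class modulo $N$. For a unit class $a$, we use a second induction on the number of $p^c\,\|\,N$ with $a\in T(p^c)$. If there are none, the indicator lies in $\mathcal B_N$. Otherwise choose such a $p$. The class $a\bmod N/p$ is the union of $a\bmod N$ and $p-1$ other classes modulo $N$. Each of these is either a non-unit class or a unit class for which that number is smaller.
\end{proof}

Put $\mathcal B=\bigcup_{d\mid N}\mathcal B_d$. By Lemma \ref{L:basis}, a rational valued function of period $N$ has a unique expression
\begin{equation}\label{E:coord}
f=\sum_{b\in\mathcal B}F_b(V)\,b ,
\end{equation}
where, for $b\in\mathcal B_d$, the polynomial $F_b\in\Q[V_p:p\mid N]$ has degree at most $v_p(N/d)$ in $V_p$. We set
\[
H=\sum_{b\in\mathcal B}\rho(b)F_b ,
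\]
and we note that $\rho(b)=1/d$ for $b\in\mathcal B_d$.

\section{Proof of Theorem \ref{T:crit}}\label{S:crit}

We first express the conditions of the theorem in the coordinates \eqref{E:coord}.

\begin{Prop}\label{P:coord}
Suppose that $f$ satisfies $(A_r)$ and $(B_r)$. Then, at the point $(1/p)_{p\mid N}$, every $F_b$ vanishes to order at least $r$, and $H$ vanishes to order at least $r+1$.
\end{Prop}

\begin{proof}
For a unit $a$ modulo $N$, consider
\[
\Phi_f(a;y)=\sum_{t\in\M(N)}\frac{f(at)}t\,y^{v(t)},
\]
which is analytic for $|y_p|<p$. Applying $Q((y_p\,\partial/\partial y_p)_p)$ and setting $y=(1,\dots,1)$ gives the sum in $(A_r)$. So at this point each $\Phi_f(a;y)$ vanishes to order at least $r$, and $\sum_a\Phi_f(a;y)$ vanishes to order at least $r+1$.

Since $\Phi_{V_pg}=(y_p/p)\Phi_g$, we have
\begin{equation}\label{E:Phi}
\Phi_f(a;y)=\sum_{b\in\mathcal B}F_b\big((y_p/p)_p\big)\,\Phi_b(a;y).
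\end{equation}
The matrix $(\Phi_b(a;y))_{a,b}$ is square by Lemma \ref{L:basis}. If $g$ is of Dirichlet type, then $\Phi_g(a;y)=g(a)$. Applying \eqref{E:Phi} to the indicators of the unit classes therefore shows that this matrix has an inverse with polynomial entries. This proves the assertion on the $F_b$.

The integers $tn$ with $n\equiv a\bmod N$ have density $1/(tN)$, so $\sum_a\Phi_b(a;1,\dots,1)=N\rho(b)$. Summing \eqref{E:Phi} over $a$, we find that $\sum_a\Phi_f(a;y)$ and $NH((y_p/p)_p)$ differ by a function vanishing to order at least $r+1$. The assertion on $H$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:crit}]
The implication $(3)\Rightarrow(1)$ is clear. Assume (2), and write
\[
f=H(V)\one+\sum_{b\neq\one}F_b(V)\big(b-\rho(b)\one\big).
\]
Let $\mathfrak a$ be the ideal generated by the $1-pV_p$. Proposition \ref{P:coord} gives $F_b\in\mathfrak a^r$ and $H\in\mathfrak a^{r+1}$. The operators $V_p$ preserve functions of mean zero, and $(1-pV_p)g$ has mean zero for every periodic $g$. This proves (3).

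For the remaining implication, define functions of Dirichlet type by
\[
g_\alpha(a)=\sum_{t\in\M(N)}\frac{f(at)}t\,v(t)^\alpha\qquad((a,N)=1).
\]
The residue of $p^v$ modulo $N$ is eventually periodic in $v$. So $g_\alpha(a)$ is a finite rational combination of products of sums $\sum v^{\alpha_p}p^{-v}$, each taken over a single value or an arithmetic progression. Hence $g_\alpha$ is rational valued. Conditions $(A_r)$ and $(B_r)$ together amount to
\begin{equation}
g_\alpha=0\ \text{ for }|\alpha|<r,\qquad \rho(g_\alpha)=0\ \text{ for }|\alpha|=r. \tag{$C_r$}
\end{equation}

Let $\zeta_a(s)=\sum_{n\equiv a\bmod N}n^{-s}$. Then
\[
L(s,f)=\sum_{a\in(\Z/N\Z)^*}\zeta_a(s)\sum_{t\in\M(N)}\frac{f(at)}{t^s},
\]
and the inner series converge absolutely for $\Re s>0$. Put $\Lambda=(\log p)_{p\mid N}$. Expanding $t^{1-s}$ gives, for $0<|s-1|<1$,
\begin{equation}\label{E:exp}
L(s,f)=\sum_\alpha\frac{(1-s)^{|\alpha|}\Lambda^\alpha}{\alpha!}\,L(s,g_\alpha).
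\end{equation}

We show by induction on $r\ge0$ that $\nu(f)\ge r$ implies $(C_r)$. For $r=0$, compare residues in \eqref{E:exp}. Suppose that $(C_r)$ holds and that $\nu(f)\ge r+1$. The coefficient of $(1-s)^r$ in \eqref{E:exp} is then zero, that is,
\begin{equation}\label{E:lead}
\sum_{|\alpha|=r}\frac{\Lambda^\alpha}{\alpha!}L(1,g_\alpha)-\sum_{|\alpha|=r+1}\frac{\Lambda^\alpha}{\alpha!}\rho(g_\alpha)=0 .
\end{equation}
By Lemma \ref{L:BBW}(2), the values $L(1,g_\alpha)$ are linear forms, with algebraic coefficients, in finitely many $\Q$-linearly independent logarithms of units. A non-trivial product of integral powers of primes is not a unit. So these logarithms and the $\log p$ are together linearly independent over $\Q$, and by Conjecture \ref{C:log} they are algebraically independent.

Comparing monomials in \eqref{E:lead}, we obtain $L(1,g_\alpha)=0$ for $|\alpha|=r$ and $\rho(g_\alpha)=0$ for $|\alpha|=r+1$. Lemma \ref{L:BBW}(1) now gives $(C_{r+1})$.
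\end{proof}

\section{A ring of jets and the proof of Theorem \ref{T:exist}}\label{S:exist}

\subsection{Choice of the period}
Put $n=r+1$, so that $2\le n\le q$. Let $K$ be a sufficiently large absolute constant, and set
\[
x=\exp(Kn),\qquad y_i=x^{(2+1/n)^i}\quad(0\le i\le n),\qquad y=y_n .
\]
For $1\le i\le n$, let $P_i$ be the set of primes in $(y_{i-1},y_i]$, and put $P'=P_1\cup\dots\cup P_n$. Let $k$ be the least integer with $2^k\ge4(2y)^{2n}$. Since $\log y\le2Kn2^n$, we have
\[
\max(n,K)<k\le10Kn^22^n\le x^{1/4}.
\]

Let $P_0$ consist of $3$, exactly one of $5$ and $7$, and the first $2k-2$ primes greater than $7$. These $2k$ primes are less than $k^2$. We choose between $5$ and $7$ so that $P=P_0\cup P'$ contains an even number of primes congruent to $3$ modulo $4$. Let $m_0$ and $m'$ be the products of the primes in $P_0$ and $P'$. Chebyshev's estimates give $8y^2\le m'\le4^y$.

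Finally, put
\[
D=\lceil8n^3\log k\rceil,\qquad U=k^{6nDk}.
\]
Let $e$ be the least odd multiple of $q$ with $e\ge3\,n!\,U^{3n}y^2$, and let $N=(m_0m')^e$. Then
\[
\log\log N\ll\log e\ll n^5k\log^2k\ll n^92^n,
\]
as the theorem requires.

\subsection{Reduction to a subset sum problem}
Take variables $z_p$ for $p\in P$, and put $w_p=z_p-p$. Let $I$ be the ideal of $\Z[z_p:p\in P]$ generated by the $w_p$, and define
\[
R=\Z[z_p:p\in P]/I^n .
\]
The monomials $w^\alpha$ with $|\alpha|<n$ form a $\Z$-basis of $R$, and so do the $z^\alpha$ with $|\alpha|<n$. For $F\in R\otimes\Q$, let $\ct(F)$ be the coefficient of $1$ in the first basis, and let $\|F\|$ be the sum of the absolute values of all its coefficients in that basis. The map $\ct$ is a ring homomorphism, and the norm is submultiplicative.

Put $\Theta=(ey)^n$. If $F$ is a product of at most $e|P|$ factors $a+w_p$ with $a\ge1$, then expanding the factors $(1+w_p/a)^{\pm1}$ gives
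\begin{equation}\label{E:norm}
\|F^{\pm1}\|\le\ct(F)^{\pm1}\sum_{i<n}(e|P|)^i\le\Theta\,\ct(F)^{\pm1}.
\end{equation}

Intervals of indices below consist of integers. For $S\subseteq P$ and $j\in[0,e]^S$, define
\[
c_j=\prod_{p\in S,\ j_p\ge1}(z_p-1)z_p^{\,j_p-1}.
\]
These polynomials have non-negative coefficients in the $w_p$, and
\begin{equation}\label{E:cells}
\sum_{j'\le j}c_{j'}=z^j,\qquad \ct(c_j)=\varphi\Big(\prod_p p^{j_p}\Big).
\end{equation}

Suppose we are given $\varepsilon_0=0$ and signs $\varepsilon_j=\pm1$ for the non-zero $j\in[0,e]^P$. Put $f(a)=\varepsilon_j$ when $N/(a,N)=\prod p^{j_p}$. This is an Erd\H{o}s function of period $N$. Grouping the integers by their greatest common divisor with $N$ gives
\[
L(s,f)=N^{-s}\zeta(s)\sum_j\varepsilon_jc_j\big((p^s)_{p\in P}\big).
\]
Each $p^s-p$ vanishes at $s=1$. Hence $\nu(f)\ge n-1=r$ as soon as
\begin{equation}\label{E:goal}
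\sum_{j\in[0,e]^P}\varepsilon_jc_j=0\quad\text{in }R .
\end{equation}
We prepare the solution of \eqref{E:goal} with four lemmas.

\subsection{Four lemmas}
The first lemma provides the reserve of sets with equal sums.

\begin{Lemma}\label{L:reserve}
There are an element $u\in R$, with $\ct(u)\ge1$ and $\|u\|\le U$, and pairwise disjoint sets
\[
E(\kappa,\alpha)\subseteq[1,e]^{P_0}\qquad\big(\kappa\in\{0,1\}^k,\ \alpha\in[0,n-1]^{P_0}\big),
\]
such that $\sum_{j\in E(\kappa,\alpha)}c_j=uz^\alpha$ in $R$.
\end{Lemma}

\begin{proof}
Split $P_0$ into $k$ pairs, and let $p,p'$ be the $i$-th pair. For $A\subseteq[0,D-1]^2$, the sum $\sum_{(a,b)\in A}z_p^{na}z_{p'}^{nb}$ has norm at most $D^2k^{4nD}<k^{5nD}$. Its coefficients are non-negative integers, and only the at most $n^2$ basis monomials in $w_p,w_{p'}$ occur. So these sums take at most $k^{5n^3D}<2^{D^2}$ values, and two different subsets have the same sum.

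Removing their intersection, we obtain disjoint sets $A_{i,0}$ and $A_{i,1}$ with a common sum $u_i$. At least one of the sets is non-empty, so $\ct(u_i)\ge1$. Now put
\[
u=u_1\cdots u_k\prod_{p\in P_0}(z_p-1),\qquad
E(\kappa,\alpha)=\Big\{na+\alpha+(1,\dots,1):a\in\prod_{i=1}^kA_{i,\kappa_i}\Big\}.
\]
The identity for the sums is immediate, and $\|u\|\le k^{5nDk+4k}\le U$. The coordinates of each index lie between $1$ and $nD\le e$. An index determines $\alpha$ through its residues modulo $n$, and then it determines $\kappa$. So the sets are disjoint.
\end{proof}

Put $M=\ct(u)^n$, so that $M\le U^n$. Since $(\ct(u)-u)^n=0$ in $R$, we have
\begin{equation}\label{E:u}
M\in uR,\qquad \|u^{-1}\|\le\sum_{i<n}\|1-u/\ct(u)\|^i\le U^n .
\end{equation}

The second lemma produces an approximate simple zero from each $P_i$. Write $N_i=\prod_{p\in P_i}p^e$ for $0\le i\le n$.

\begin{Lemma}\label{L:greedy}
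For $1\le i\le n$ there are signs $\sigma_i(j)$, $j\in[0,e]^{P_i}$, such that $G_i=\sum_j\sigma_i(j)c_j$ satisfies
\[
|\ct(G_i)|\le N_i\,(2m_0)^{-e}.
\]
\end{Lemma}

\begin{proof}
Put $\tau=N_i(2m_0)^{-e}$, and list the numbers $\varphi(\delta)$, $\delta\mid N_i$, as $a_1\ge a_2\ge\cdots$. We claim that
\begin{equation}\label{E:tail}
a_h\le\tau+\sum_{h'>h}a_{h'}\qquad\text{for every }h .
\end{equation}
We may suppose that $a_h=\varphi(\delta)>\tau$, so that $N_i/\delta<(2m_0)^e$. Let $S$ be the set of primes with $p^2\mid\delta$. Each prime of $P_i\setminus S$ contributes a factor at least $x^{e-1}$ to $N_i/\delta$. Hence $|P_i\setminus S|\le\log(2m_0)\le\sqrt x$. By Mertens' theorem,
\[
\sum_{p\in S}\log\Big(1+\frac1p\Big)\ge\log\Big(2+\frac1n\Big)-O\Big(\frac1{Kn}\Big)\ge\log2 .
\]
If $d>1$ is a product of distinct primes of $S$, then $\varphi(\delta/d)=a_h/d$. These terms come after $a_h$ in the list, and their sum is $a_h(\prod_{p\in S}(1+1/p)-1)\ge a_h$. This proves \eqref{E:tail}.

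Choose the signs one at a time, each opposite to the sign of the preceding partial sum. The partial sums satisfy $|s_h|\le\max(|s_{h-1}|-a_h,\,a_h)$. By \eqref{E:tail} and induction, $|s_h|\le\tau+\sum_{h'>h}a_{h'}$. By \eqref{E:cells}, the last partial sum is $\ct(G_i)$.
\end{proof}

The third lemma makes the correction modulo $2M$. Call a non-zero index $j\in[0,e]^P$ \emph{thin} if, after one coordinate is removed, the others have sum less than $n$. A thin index has at most $n$ non-zero coordinates.

\begin{Lemma}\label{L:cong}
Any choice of signs $\varepsilon_j$, $0\ne j\in[0,e]^P$, can be altered at thin indices so that $\sum_{j\neq0}\varepsilon_jc_j\in2MR$.
\end{Lemma}

\begin{proof}
Let $J$ be the ideal of $R$ generated by the $z_p-1$, and put $Z=\prod_{p\in P}z_p$.

\textbf{Parity.} We first show that $Z^e-1\in2J$. In the polynomial ring,
\[
Z^e-1=\sum_p(z_p^q-1)h_p,\qquad h_p=\frac{z_p^e-1}{z_p^q-1}\prod_{p'<p}z_{p'}^e .
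\]
Put $Y=\sum_pw_p^qh_p$. As $q$ is a power of $2$ and the primes are odd, $Y\equiv Z^e-1\bmod2$. The value of $Y$ at $z=(1,\dots,1)$ is
\[
2^q\,\frac eq\sum_{p\in P}\Big(\frac{p-1}2\Big)^q .
\]
The sum is even by our choice of $P_0$, so this value equals $2^{q+1}b$ with $b\in\Z$. The polynomial $Y'=Y-2bw_3^q$ lies in $I^n$, is congruent to $Z^e-1$ modulo $2$, and vanishes at $(1,\dots,1)$. So $Z^e-1-Y'$ is twice an integer polynomial vanishing at $(1,\dots,1)$, which proves the claim.

We have $c_j\in J$ for $j\ne0$, and $\sum_{j\neq0}c_j=Z^e-1$. It follows that $\sum_{j\ne0}\varepsilon_jc_j=2\eta$ for some $\eta\in J$.

\textbf{Generators modulo $M$.} Put $T=n!\,M\varphi(M)$, and let $\ell^a\,\|\,M$. If $p\neq\ell$, then $z_p^{\varphi(M)}\equiv1+\omega\bmod\ell^a$ with $\omega\in IR$. Since $M$ divides $\binom{n!M}{i}$ for $0<i<n$, we get $z_p^T\equiv1\bmod\ell^a$. If $p=\ell$, the binomial expansion of $(p+w_p)^T$ gives $z_p^T\equiv0\bmod\ell^a$. Therefore
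\begin{equation}\label{E:idem}
z_p^{2T}\equiv z_p^T\bmod M\qquad(p\in P).
\end{equation}

Let $J'$ be the ideal generated by the $z_p^T(z_p-1)$. If $\ell\notin P$, then $J$ and $J'$ agree modulo $\ell^a$. If $\ell\in P$, both become the unit ideal, because $z_3^T(z_3-1)$ is a unit modulo $\ell^a$ when $\ell>3$, and $z_{11}^T(z_{11}-1)$ is one when $\ell=3$. So $J$ and $J'$ agree modulo $M$.

As a group, $J'$ is generated by the $z_p^T(z_p-1)z^\alpha$ with $|\alpha|<n$. Let $\mathcal G$ be the set of indices which have one coordinate in $(T,T+n]$ and whose other coordinates have sum less than $n$. By \eqref{E:cells}, each of these generators is a sum of $c_j$ with $j\in\mathcal G$. Hence $\eta$ is congruent modulo $M$ to an integer combination of these $c_j$.

\textbf{Changing signs.} For $j\in\mathcal G$, add $iT$ to its large coordinate, where $0\le i<2M$. The resulting indices are thin, and they lie in $[0,e]^P$ because $(2M+1)T\le e$. Different pairs $(j,i)$ give different indices. By \eqref{E:idem}, the corresponding polynomials are all congruent to $c_j$ modulo $M$.

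At least $M$ of these $2M$ indices carry the same sign. By reversing a suitable number of them, we can change $\eta$ by any multiple of $c_j$ modulo $M$. Doing so for each $j\in\mathcal G$, we reach $\eta\in MR$.
\end{proof}

The last lemma writes elements of $R$ with bounded coefficients. Let $c^*$ denote $c_j$ for $j=(e-n,\dots,e-n)\in[0,e]^{P'}$.

\begin{Lemma}\label{L:digits}
If $F\in R$ and $\|F/c^*\|\le1$, then
\[
F=\sum_{\alpha\in[0,n-1]^{P_0}}\ \sum_{j\in[0,e]^{P'}}h(\alpha,j)\,z^\alpha c_j
\]
for some integers $h(\alpha,j)$ with $|h(\alpha,j)|\le2^{k-1}$.
\end{Lemma}

\begin{proof}
Let $\mathcal I=[0,n-1]^{P_0}\times[0,e]^{P'}$, and put $b_i=z^\alpha c_j$ for $i=(\alpha,j)\in\mathcal I$. The $b_i$ form a basis of the lattice $\mathcal V$ of integer polynomials whose exponents lie in $\mathcal I$. The map $\mathcal V\to R$ is onto.

We have $w_pb_i=b_{i'}-ab_i$, where $a\in\{p-1,p\}$ and $i'$ is obtained from $i$ by increasing the coordinate at $p$ by one. So if $|\beta|\le n$ and $i+\beta\in\mathcal I$, then $w^\beta b_i$ involves only the $b_{i'}$ with $i\le i'\le i+\beta$, and its coefficients are at most $(2y)^n$ in absolute value.

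By hypothesis, $F$ is the image of a polynomial
\[
F_1=c^*\sum_{|\beta|<n}t_\beta w^\beta\in\mathcal V\otimes\R,\qquad\sum_\beta|t_\beta|\le1 .
\]
The coordinates of $F_1$ in the basis $(b_i)$ are at most $(2y)^n$ in absolute value. Also, $F$ is the image of some $F_2\in\mathcal V$.

The kernel of $\mathcal V\otimes\R\to R\otimes\R$ is spanned by the $w^\gamma$ with $\gamma\in\mathcal I$ and $|\gamma|\ge n$. It is therefore spanned by the integer polynomials $w^\beta b_i$ with $|\beta|=n$ and $i+\beta\in\mathcal I$. Write $F_2-F_1=\sum t_{\beta,i}w^\beta b_i$. Then
\[
F_2-\sum\lfloor t_{\beta,i}\rfloor\,w^\beta b_i=F_1+\sum\{t_{\beta,i}\}\,w^\beta b_i
\]
lies in $\mathcal V$ and has image $F$. There are at most $y^n$ choices of $\beta$, and for each of them a given basis element occurs in $w^\beta b_i$ for at most $2^n$ values of $i$. So every coordinate has absolute value at most $(2y)^n+(2y)^{2n}\le2^{k-1}$.
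\end{proof}

\subsection{Choice of the signs}

\begin{proof}[Proof of Theorem \ref{T:exist}]
\textbf{An approximate solution.} On $[0,e]^{P_0}$, let $\sigma_0$ be $-1$ on the sets $E(\kappa,\alpha)$ with $\kappa_1=1$, and $+1$ elsewhere. Put $G_0=\sum_j\sigma_0(j)c_j$. With the signs of Lemma \ref{L:greedy}, we start from
\[
\varepsilon_j=\prod_{i=0}^n\sigma_i(j|_{P_i})\qquad(j\in[0,e]^P),
\]
so that $\sum_j\varepsilon_jc_j=G_0G_1\cdots G_n$.

The $c_j$ have non-negative coefficients, so \eqref{E:norm} and \eqref{E:cells} give
\[
\|G_i-\ct(G_i)\|\le\|G_i\|\le\Theta N_i .
\]
The product $\prod_{i=1}^n(G_i-\ct(G_i))$ is zero in $R$. Replacing the factors $G_1,\dots,G_n$ by $G_i-\ct(G_i)$ one at a time, we obtain
\[
\|G_0G_1\cdots G_n\|\le\sum_{i=1}^n|\ct(G_i)|\prod_{\substack{0\le i'\le n\\ i'\ne i}}\Theta N_{i'}
\le n\Theta^n\frac{N}{(2m_0)^e}=n\Theta^n\Big(\frac{m'}2\Big)^e .
\]

\textbf{The congruence.} Replace $\varepsilon_0$ by $0$ and apply Lemma \ref{L:cong}. Let $W$ be the new value of $\sum_j\varepsilon_jc_j$. There are at most $(e|P|+1)^n\le\Theta$ thin indices, and each has $\|c_j\|\le(y+1)^{e+n}\le(m'/2)^e$. Hence
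\[
W\in2MR,\qquad\|W\|\le(n+3)\,\Theta^n(m'/2)^e .
\]
By \eqref{E:u}, we can write $W=2uF$ with $F\in R$ and $\|F\|\le U^n\|W\|$. Since $\ct(c^*)\ge(m')^{e-n-1}$, the estimate \eqref{E:norm} gives
\[
\|F/c^*\|\le(n+3)\,\Theta^{n+1}\,U^n\,(m')^{n+1}\,2^{-e}.
\]
We have $n\le\log y$, $y\le\sqrt e$, $U^n\le e$ and $m'\le4^y$. So the logarithm of the factor in front of $2^{-e}$ is $O(\sqrt e\log e)$. As $K$ is large, $\|F/c^*\|\le1$.

\textbf{The exact solution.} Take the integers $h(\alpha,j)$ given by Lemma \ref{L:digits}. The sets $E(\kappa,\alpha)\times\{j\}$, with $j\in[0,e]^{P'}$, are pairwise disjoint. Their indices have at least $2k>n$ non-zero coordinates, so their signs were not altered in the previous step.

Fix $(\alpha,j)$. The sign is constant on each of the $2^k$ sets $E(\kappa,\alpha)\times\{j\}$, and each of the two signs occurs on $2^{k-1}$ of them. Reverse the sign on $|h(\alpha,j)|$ of those sets whose sign is that of $h(\alpha,j)$. By Lemma \ref{L:reserve}, this subtracts $2h(\alpha,j)\,uz^\alpha c_j$ from the sum. After this has been done for every $(\alpha,j)$, the sum is $W-2uF=0$. This is \eqref{E:goal}.
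\end{proof}

\section{A sieve bound and its sharpness}\label{S:sieve}

\begin{proof}[Proof of Theorem \ref{T:upper}]
We use the orthogonal polynomials of the geometric distribution \cite{Gt}. Define $Q_{p,i}(v)$ by
\[
\sum_{i\ge0}Q_{p,i}(v)\,X^i=\frac{(1-X)^v}{(1-X/p)^{v+1}}.
\]
Then $Q_{p,i}$ is a real polynomial of degree at most $i$, and $Q_{p,i}(0)=p^{-i}$. For small $X$ and $Y$, summing a geometric series gives
\[
\sum_{v\ge0}p^{-v}\frac{(1-X)^v(1-Y)^v}{(1-X/p)^{v+1}(1-Y/p)^{v+1}}=\frac1{(1-1/p)(1-XY/p)} .
\]
So $\sum_{v}p^{-v}Q_{p,i}(v)Q_{p,i'}(v)$ equals $p^{-i}/(1-1/p)$ if $i=i'$, and is zero otherwise.

Let $G$ be the left side of \eqref{E:half}, and put
\[
S(t)=\sum_{\substack{d\in\M(N)\\ \Omega(d)\le k}}\ \prod_{p\mid N}Q_{p,v_p(d)}(v_p(t)).
\]
This is a polynomial of degree at most $k$ in $v(t)$, and
\[
S(1)=G,\qquad\sum_{t\in\M(N)}\frac{S(t)^2}t=\frac N{\varphi(N)}\,G .
\]
Suppose that $\nu(f)\ge2k+1$, and let $a$ be a unit at which $|f|$ is maximal. Theorem \ref{T:crit} gives $\sum_tf(at)S(t)^2/t=0$. Separating the term $t=1$, we obtain
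\[
G^2\le\frac N{\varphi(N)}\,G-G^2,
\]
which contradicts \eqref{E:half}.

For the last assertion, give $d\in\M(N)$ the probability $\varphi(N)/(Nd)$. Then \eqref{E:half} says that $\Omega(d)\le k$ has probability greater than $1/2$. The mean of $\Omega(d)$ is $\mu=\sum_{p\mid N}1/(p-1)\le\lambda(N)+1$, and its variance is $\sum_{p\mid N}p/(p-1)^2\le2\mu$. By Chebyshev's inequality, $k=\lfloor\mu+3\sqrt\mu\rfloor$ satisfies \eqref{E:half}.
\end{proof}

The next lemma shows that no other polynomial weight does essentially better.

\begin{Lemma}\label{L:dual}
Let $m$ and $r$ be as in Theorem \ref{T:sharp}. Every non-zero real polynomial $Q$ of degree at most $r$ satisfies
\[
|Q(0)|<\sum_{1<t\in\M(m)}\frac{|Q(v(t))|}t .
\]
\end{Lemma}

\begin{proof}
The right side is positive. So if the lemma fails, we may assume that $Q(0)=1$ and that the right side is at most $1$. Write $\lambda=\lambda(m)$, and note that $\lambda>4$.

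Let $d_z$ be the multiplicative function with $d_z(p^v)=z(z+1)\cdots(z+v-1)/v!$. For $|z|\le1$ we have $|d_z(t)|\le1$ and
\[
\sum_{t\in\M(m)}\frac{d_z(t)}t\,y^{v(t)}=\prod_{p\mid m}\Big(1-\frac{y_p}p\Big)^{-z}.
\]
Apply $Q((y_p\,\partial/\partial y_p)_p)$ and set every $y_p=1$. This gives
\[
g(z):=\sum_{t\in\M(m)}\frac{d_z(t)Q(v(t))}t=A(z)\exp(\lambda z),
\]
where $A$ is a polynomial of degree at most $r$. We have $g(0)=1$ and $|g-1|\le1$ on the unit disc. By Schwarz's lemma, $\Re g>0$ on the open disc, and hence $|g'/g|\le2/(1-|z|^2)$ there.

In particular, every zero $a$ of $A$ has $|a|\ge1$, so that $\Re\,z/(z-a)\le1/2$ for $|z|<1$. At $z=-\theta$ with $0<\theta<1$ we find
\[
\frac r2\ge\Re\frac{zA'(z)}{A(z)}=\lambda\theta+\Re\frac{zg'(z)}{g(z)}\ge\lambda\theta-\frac1{1-\theta}.
\]
The choice $\theta=1-\lambda^{-1/2}$ gives $r\ge2\lambda-4\sqrt\lambda$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sharp}]
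The real polynomials of degree at most $r$ form a finite dimensional space. By Lemma \ref{L:dual} and compactness of its unit sphere, there are a finite set $\mathcal T\subseteq\M(m)\setminus\{1\}$ and a number $\theta<1$ such that
\[
|Q(0)|\le\theta\sum_{t\in\mathcal T}\frac{|Q(v(t))|}t\qquad(\deg Q\le r).
\]
By the Hahn--Banach theorem, there are real numbers $b_t$ with $|b_t|\le\theta$ and
\[
Q(0)+\sum_{t\in\mathcal T}\frac{b_t\,Q(v(t))}t=0\qquad(\deg Q\le r).
\]
This is a linear system with rational coefficients, so it has a rational solution with $|b_t|\le1$. Put $b_1=1$, and $b_t=0$ for the remaining $t\in\M(m)$.

Let $f(n)=b_t$, where $t$ is the largest divisor of $n$ in $\M(m)$. A power of $m$ is a period of $f$, and
\[
L(s,f)=\zeta(s)\prod_{p\mid m}(1-p^{-s})\sum_tb_tt^{-s}.
\]
Since $(\log t)^i$ is a polynomial of degree $i$ in $v(t)$, the last sum vanishes to order at least $r+1$ at $s=1$.
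\end{proof}

\section{A parity obstruction and the proof of Theorem \ref{T:power}}\label{S:parity}

\begin{proof}[Proof of Theorem \ref{T:power}]
By Theorem \ref{T:crit}, Proposition \ref{P:coord} applies to $f$. By Lemma \ref{L:basis}, the $F_b$ have integer coefficients, and their reductions modulo $2$ depend only on $f$ modulo $2$. Let $\Z_{(2)}$ be the ring of rational numbers with odd denominator.

\textbf{Erd\H{o}s functions.} The $N-1$ signs in a period have sum zero, so $N$ is odd. We have $f\equiv\one-V_N\one\bmod2$. Thus $F_b\equiv0\bmod 2$ for $b\ne\one$, and
\[
H\equiv1-\prod_{p\mid N}V_p^{v_p(N)}\pmod 2\qquad\text{in }\Z_{(2)}[V_p:p\mid N].
\]
Fix $p\mid N$, and substitute $V_\ell=1/\ell$ for the other primes $\ell$. We obtain a polynomial in $\Z_{(2)}[V_p]$ which is divisible by $(V_p-1/p)^{r+1}$. Modulo $2$, it follows that $(V_p-1)^{r+1}$ divides $V_p^{c}-1$, where $c=v_p(N)$. The multiplicity of $1$ as a root of $V_p^c-1$ over $\mathbb F_2$ is $2^{v_2(c)}$. Hence $q\mid c$.

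\textbf{Sign functions.} Now $N$ is even and $f\equiv\one\bmod2$. Thus $F_\one\equiv1\bmod2$, and $F_b\equiv0\bmod 2$ for $b\neq\one$. Suppose that $v_2(N)\le r$, and substitute $V_\ell=1/\ell$ for all odd primes $\ell\mid N$.

If $b\in\mathcal B_d$ with $d$ even, then $F_b$ becomes a polynomial in $V_2$ of degree less than $r$ with a zero of order at least $r$, so it vanishes. The remaining $b$ have $\rho(b)\in\Z_{(2)}$. So $H$ becomes a polynomial in $\Z_{(2)}[V_2]$ congruent to $1$ modulo $2$, and in particular it is not zero. But it has degree at most $r$ and a zero of order at least $r+1$. This contradiction proves the theorem.
\end{proof}

\section{Some further comments}\label{S:end}
\begin{itemize}
\item We have not determined the constant in Corollary \ref{Cor:growth}. The value $1/\log2$ arises because each order of vanishing uses a separate set of primes with $\prod(1+1/p)$ slightly larger than $2$. By Theorem \ref{T:sharp}, a bound for Erd\H{o}s functions better than $(2-o(1))\lambda(N)$ must use more about their values than $|f(n)|\le|f(1)|$.
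\item Conjecture \ref{C:log} enters only through equation \eqref{E:lead}. For a given $r$, Theorem \ref{T:crit} requires only that linearly independent logarithms of cyclotomic units and of primes satisfy no non-trivial homogeneous relation of degree at most $r$ with algebraic coefficients. We do not know how to prove the upper bound in Corollary \ref{Cor:growth} without an input of this kind.
\item Tengely's example shows that the second part of Theorem \ref{T:power} is sharp for $r=1$. We leave open whether, for every $r$, there is a sign function with $\nu(f)=r$ and a period not divisible by $2^{r+2}$.
\end{itemize}

\end{document}
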